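\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Sc}{\mathbb{S}^1}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator*{\essinf}{ess\,inf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Kotani theory for cocycles of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a family of cocycles of $C^1$ circle diffeomorphisms over any ergodic transformation, depending monotonically and analytically on a parameter. We prove that almost every member of the family is either measurably Morse--Smale, or is conjugate to a cocycle of rotations by absolutely continuous homeomorphisms. The proof is based on a non-linear substitute for the Thouless formula, which ties the fibered rotation number and the Lyapunov exponents to one holomorphic function. As applications, we extend three theorems from projective maps to arbitrary diffeomorphisms: Herman's lower bound for the averaged Lyapunov exponent, Kotani's theorem on non-deterministic cocycles, and Avila's theorem on density of non-zero exponents.
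\end{abstract}

\maketitle

\section{Introduction}

The fibered rotation number was introduced by Johnson and Moser \cite{JM} and by Herman \cite{H}. For a Schr\"odinger cocycle, the rotation number and the Lyapunov exponent are, up to normalization, the real and imaginary parts of the boundary values of one holomorphic function of the energy. This is the Thouless formula. Complexification of the parameter is behind much of what is known about Lyapunov exponents of $\mathrm{SL}(2,\R)$ cocycles over a general ergodic base, including Kotani theory \cite{K,S,DS,AK}, the Herman--Avila--Bochi formula \cite{H,AB}, and density of positive exponents \cite{Av}.

Some parts of this theory are known to survive when projective maps are replaced by arbitrary circle diffeomorphisms. Gorodetski and Kleptsyn \cite{GK} proved log-H\"older continuity of the rotation number. Duarte, Gorodetski, and Kleptsyn \cite{DGK} expressed its increments through invariant measures, and deduced H\"older continuity for random systems. These results concern the rotation number alone, and the authors of \cite{DGK} point out the lack of a non-linear counterpart of the Thouless formula. The known methods of deciding whether a non-linear cocycle contracts or rotates typically need either an independent, Markov, or hyperbolic structure in the base, as in the invariance principle \cite{AV,M}, or a perturbative regime, as in \cite{J,KWYZ}.

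Here we describe the dynamics of almost every cocycle in a monotone family, with no assumption on the base other than ergodicity and with no small parameter (Theorem \ref{t.main}). Either there are finitely many ergodic measures, all of them atomic on the fibers and with non-zero exponents, or there is only one, and it has a positive square integrable density. The main tool is Theorem \ref{t.Thouless}, a non-linear version of the Thouless formula. In it the classical identity is replaced by a sharp inequality.

We give three applications. Theorem \ref{t.Herman} bounds the parameter average of the exponents from below by a quantity that does not depend on the base dynamics. Theorem \ref{t.Kotani} says that for a non-deterministic cocycle the exponents are non-zero for almost every parameter. Theorem \ref{t.dense} says that every cocycle acquires non-zero exponents after an arbitrarily small analytic perturbation.

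\subsection*{Plan of the paper}
Section \ref{s.main} contains the statements and their relation to earlier work. In Section \ref{s.complex} we construct the complex rotation number of a cocycle and prove Theorems \ref{t.Thouless} and \ref{t.Herman}. Theorem \ref{t.main} is proved in Section \ref{s.dich}, and Theorems \ref{t.Kotani} and \ref{t.dense} in Section \ref{s.appl}.

\section{Main results}\label{s.main}

Let $T$ be an invertible ergodic measure preserving transformation of a standard probability space $(X,\mu)$. We write $\E$ for integration with respect to $\mu$. A \emph{cocycle} is a measurable family $f=(f_x)_{x\in X}$ of lifts to $\R$ of orientation preserving $C^1$ diffeomorphisms of $\Sc=\R/\Z$ such that, for some constant $M$,
\begin{equation}\label{e.M}
M^{-1}\le f_x'\le M,\qquad |f_x(0)|\le M .
\end{equation}
Set $f^n_x=f_{T^{n-1}x}\circ\dots\circ f_x$. An \emph{invariant measure} is a probability measure $\nu$ on $X\times\Sc$ that projects to $\mu$ and is preserved by $(x,y)\mapsto(Tx,f_x(y))$. Such measures exist \cite[Theorem 1.5.10]{Ar}, and we denote their conditional measures by $\nu_x$. The fibered rotation number and the Lyapunov exponent are
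\[
\rho(f)=\int (f_x(y)-y)\,d\nu,\qquad \lambda(\nu)=\int\log f'_x(y)\,d\nu .
\]
The first integral does not depend on $\nu$.

If $\nu$ is ergodic, the invariant function $\nu_x(\{y\})$ is constant. So either almost every $\nu_x$ is equidistributed on a finite number $d(\nu)$ of points, or almost every $\nu_x$ has no atoms, in which case we set $d(\nu)=\infty$. Define $\Lambda(f)\in[0,\log M]$ by
\[
\frac1{\Lambda(f)}=\sum_{\nu\ \mathrm{ergodic}}\frac{d(\nu)}{|\lambda(\nu)|}.
\]
Then $\Lambda(f)>0$ if and only if there are finitely many ergodic measures, each of them has $d(\nu)<\infty$, and each has $\lambda(\nu)\neq0$. We call such a cocycle \emph{measurably Morse--Smale}. For the projectivization of an $\mathrm{SL}(2,\R)$ cocycle, $\Lambda$ is the usual Lyapunov exponent $L$: when $L>0$, there are two ergodic measures, with $d=1$ and $\lambda=\pm2L$.

A family of cocycles $f_E$, where $E$ runs over an open interval $J$, is called a \emph{monotone family} if
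\[
\partial_E f_{E,x}(y)=W_E(Tx,f_{E,x}(y)),\qquad \inf W>0.
\]
Here we require that $W_E(x,y)$ extend holomorphically in $E$ to a complex neighbourhood of $J$, where it is measurable in $x$, $C^1$ in $y\in\Sc$, and bounded together with $\partial_yW$. We write $\rho(E)$ and $\Lambda(E)$ for $\rho(f_E)$ and $\Lambda(f_E)$.

The basic example is the family $f_x+E$, where $f$ is any cocycle and $W\equiv1$. Every family that is analytic in $(E,y)$, uniformly in $x$, and has $\inf\partial_Ef>0$ is also monotone. This includes the second iterate of a Schr\"odinger cocycle with a bounded potential, over each ergodic component of $T^2$.

\subsection{The dichotomy for almost every parameter}

\begin{theorem}\label{t.main}
Let $f_E$ be a monotone family. For Lebesgue almost every $E\in J$, exactly one of the following holds.
\begin{itemize}
\item[(i)] The cocycle $f_E$ is measurably Morse--Smale.
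\item[(ii)] The cocycle $f_E$ has a unique invariant measure. It has a density $p\in L^2(X\times\Sc)$, and $p>0$ almost everywhere. The homeomorphisms $h_x(y)=\int_0^yp(x,s)\,ds$ conjugate $f_E$ to a cocycle of rotations,
\[
h_{Tx}\circ f_{E,x}=h_x+c(x),
\]
and
\begin{equation}\label{e.derivative}
\rho'(E)=\E\int_{\Sc}W_E\,p^2\,dy .
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
For projective cocycles, the existence of a conjugacy at almost every parameter with zero exponent is the core of Kotani theory, see \cite{K,S,DS}, and \cite{AK} for general monotone families. Formula \eqref{e.derivative} is the infinitesimal form of the increment formula of \cite{DGK}. A complex version of that formula, \eqref{e.cross} below, is used in the proof.
\end{remark}

When $X$ is a point, we get a Denjoy theorem for almost every parameter in the class $C^1$, where the Denjoy theorem itself fails.

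\begin{coro}
Let $g$ be an orientation preserving $C^1$ circle diffeomorphism. For almost every $E$, the map $g+E$ is either Morse--Smale, or conjugate to a rotation by a homeomorphism that is absolutely continuous together with its inverse.
\end{coro}

For $C^\infty$ maps this is known, with a smooth conjugacy, by Tsujii's theorem \cite{Ts} and the Herman--Yoccoz theory. Our proof does not use the arithmetic of the rotation number.

\subsection{A non-linear analog of the Thouless formula}

For a disc $D$ centered on $\R$, let $D^+=\{z\in D\mid \Im z>0\}$.

\begin{theorem}\label{t.Thouless}
Let $f_E$ be a monotone family. Every point of $J$ is the center of a disc $D$ for which there is a bounded holomorphic function $\tau$ on $D^+$, with $\Im\tau>0$, such that the following holds. For every $E\in D\cap\R$, every limit point $\tau_0$ of $\tau(E+i\eta)$ as $\eta\to0+$ satisfies
\begin{equation}\label{e.disc}
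\pi\,|\tau_0-\rho(E)|^2\le\Lambda(E)\,\Im\tau_0 .
\end{equation}
\end{theorem}

In other words, $\tau_0$ lies in the disc with diameter $[\rho(E),\rho(E)+i\Lambda(E)/\pi]$.

For the family $f_x+E$ the function $\tau$ is global, and its mean value can be computed. We use the conformal welding theorem, see \cite[Section 5.10]{AIM}. For a lift $g$ of a $C^1$ circle diffeomorphism, it provides conformal maps $\Phi_+,\Phi_-$ from the upper and the lower half of $\CC/\Z$ onto the two sides of a Jordan curve in $\CC/\Z$, such that
\[
\Phi_-\circ g=\Phi_+\ \text{ on }\R,\qquad \Phi_\pm(\zeta)=\zeta+c_\pm+o(1)\ \text{ as }\Im \zeta\to\pm\infty .
\]
Set $\kappa(g)=\pi\Im(c_+-c_-)$. By the area theorem, $\kappa(g)\geq 0$, with equality only for rotations; see \eqref{e.kappa}.

\begin{theorem}\label{t.Herman}
For the family $f_x+E$, the function $\tau$ can be taken holomorphic in the whole upper half-plane, with $\tau(z)-z$ bounded and $1$-periodic. The function $\gamma(E)=\pi\Im\tau(E+i0)$ satisfies
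\[
\Lambda(E)\ge\gamma(E)\ \text{ for almost every }E,\qquad \int_0^1\gamma(E)\,dE=\E\,\kappa(f_x).
\]
In particular, unless almost every $f_x$ is a rotation, $f+E$ is measurably Morse--Smale for a set of parameters of positive measure.
\end{theorem}

\begin{remark}
If $g$ is the projectivization of $A\in\mathrm{SL}(2,\R)$, then $\kappa(g)=\log\frac{\|A\|+\|A\|^{-1}}2$. So Theorem \ref{t.Herman} extends Herman's inequality \cite{H}. For projective cocycles that inequality is an equality \cite{AB}. Hence $\gamma=L$, and \eqref{e.disc} forces $\tau(E+i0)=\rho(E)+iL(E)/\pi$ almost everywhere. This is the Thouless formula for such a family. For non-linear maps the identity fails, see Remark \ref{r.sharp}.
\end{remark}

\begin{remark}
For a single analytic diffeomorphism, $\tau$ is the complex rotation number of V.\,I.~Arnold \cite{A}, studied by Risler \cite{R} and by Buff and Goncharuk \cite{BG}. The paper \cite{BG} contains an estimate of the type \eqref{e.disc}, modeled on the Yoccoz inequality, as well as the link with welding. There $\tau$ is the modulus of an elliptic curve. Over a general base there is no such curve, and we define $\tau$ by solving a stationary Beltrami equation.
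\end{remark}

\begin{coro}\label{c.HO}
Let $\omega$ be irrational, and let $g$ be an orientation preserving $C^1$ circle diffeomorphism other than a rotation. Then the torus map $(x,y)\mapsto(x+\omega,\,g(y)+x)$ is measurably Morse--Smale, with $\Lambda\ge\kappa(g)$.
\end{coro}

Indeed, adding $E$ amounts to translating $x$, so $\Lambda(E)$ is constant. Maps of this form have no continuous invariant graphs. They were proposed by Hunt and Ott \cite{HO} as examples with robust strange non-chaotic attractors.

\subsection{Non-deterministic cocycles and density of non-zero exponents}

We say that a cocycle is \emph{deterministic} if the derivative $f'_x\in C(\Sc)$ coincides almost surely with a measurable function of the past $(f_{T^{-1}x},f_{T^{-2}x},\dots)$.

\begin{theorem}\label{t.Kotani}
If the cocycle $f$ is not deterministic, then $f+E$ is measurably Morse--Smale for almost every $E$.
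\end{theorem}

This is the non-linear version of Kotani's theorem \cite{K,S}. It requires no independence, Markov property, or mixing.

\begin{theorem}\label{t.dense}
For every cocycle $f$ there is a real-analytic circle diffeomorphism $g$, as close as we wish to the identity on any given strip around $\R$, such that the cocycle $(g\circ f_x)_{x\in X}$ is measurably Morse--Smale.
\end{theorem}

Since $g$ does not depend on $x$, measurably Morse--Smale cocycles are dense among the $C^r$ skew products, $1\le r\le\infty$, and among the analytic ones, over any given map of a compact manifold with a given ergodic measure. For $\mathrm{SL}(2,\R)$ cocycles, density of positive exponents is due to Avila \cite{Av}, and our proof uses his regularization argument.

\section{The complex rotation number}\label{s.complex}

\subsection{Construction}

We insert between consecutive maps of the cocycle a unit interval of time during which the circle is moved by a \emph{complex} vector field. Let $A=[0,1]\times\Sc$, with coordinates $(t,y)$, and let
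\[
\mathcal B=\{b\in L^\infty(X\times A;\CC)\mid \essinf\Im b>0\}.
\]

\begin{prop}\label{p.exist}
For every cocycle $f$ and every $b\in\mathcal B$ there are $\Phi=y+\varphi(x,t,y)$, with $\varphi\in L^2(X;H^1(A))$, and $c\in L^2(X)$, such that
\begin{equation}\label{e.Phi}
\Phi_t+b\,\Phi_y=0,\qquad \Phi(Tx,0,f_x(y))=\Phi(x,1,y)+c(x).
\end{equation}
The solution is unique up to adding a function of $x$ to $\Phi$. The number $\tau(f,b):=\E\,c$ and the function $\Phi_y\in L^2(X\times A)$ depend holomorphically on $b$, and
\begin{equation}\label{e.area}
\Im\tau(f,b)=\E\int_A\Im b\;|\Phi_y|^2\ \ge\ \essinf\Im b .
\end{equation}
\end{prop}

Boundary values are understood as traces. Adding a function of $x$ to $\Phi$ changes $c$ by a coboundary, so $\tau$ is well defined.

The proof uses the symplectic action of diffeomorphisms on $H^{1/2}$, see \cite{NS}. Let $\mathcal H=L^2(X;H^{1/2}(\Sc)/\CC)$, with the norm and the Hermitian form
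\[
\|u\|^2=\E\sum_k|k|\,|\hat u_k|^2,\qquad Q(u,v)=\E\sum_kk\,\hat u_k\overline{\hat v_k}=\frac1{2\pi i}\,\E\int\bar v\,du .
\]
We write $Q(u)=Q(u,u)$, and denote by $u_\pm$ the parts of $u$ with positive and negative frequencies. The operator $(Uu)(x)=u(Tx)\circ f_x$ is bounded and invertible by \eqref{e.M} and the double integral formula for the $H^{1/2}$ norm. By a change of variables, it preserves $Q$. For $|q|<1$, let $K$ multiply $\hat u_k$ by $q^{|k|}$, and set
\[
\mathcal M_qu=U(Ku_++u_-)-(u_++Ku_-).
\]
This operator depends holomorphically on $q$.

\begin{lemma}\label{l.Mq}
The operator $\mathcal M_q$ is invertible for all $|q|<1$.
\end{lemma}

\begin{proof}
We have
\[
Q(u_++Ku_-)-Q\bigl(U(Ku_++u_-)\bigr)=\|u\|^2-\|Ku\|^2\ge(1-|q|^2)\|u\|^2 .
\]
The left hand side is at most $C\|\mathcal M_qu\|\,\|u\|$, so $\mathcal M_q$ is bounded below. To see that its range is dense, suppose that $Q(\mathcal M_qu,v)=0$ for all $u$, and put $\tilde v=U^{-1}v$. Taking $u=u_+$ and $u=u_-$, we get $v_+=K^*\tilde v_+$ and $\tilde v_-=K^*v_-$. Thus
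\[
0=Q(\tilde v)-Q(v)\ge(1-|q|^2)\left(\|\tilde v_+\|^2+\|v_-\|^2\right),
\]
and $v=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.exist}]
Consider the operator
\[
\mathcal L_b\varphi=\bigl(\varphi_t+b\varphi_y,\ U\varphi|_{t=0}-\varphi|_{t=1}\bigr)
\]
from $L^2(X;H^1(A)/\CC)$ to $L^2(X\times A)\oplus\mathcal H$. Let $\mathcal L_b\varphi=(\psi,v)$. Fourier series give $\Im\E\int\varphi_t\overline{\varphi_y}\,dy=-\pi\frac d{dt}Q(\varphi|_t)$. Since $U$ preserves $Q$, it follows that
\[
\E\int_A\Im b\,|\varphi_y|^2=\Im\E\int_A\psi\,\overline{\varphi_y}+\pi Q(\varphi|_{t=1})-\pi Q(\varphi|_{t=1}+v).
\]
Together with $\varphi_t=\psi-b\varphi_y$ and the trace inequality, this gives $\|\varphi\|\le C\|\mathcal L_b\varphi\|$, locally uniformly in $b$. The set $\mathcal B$ is convex. So, by the method of continuity, all $\mathcal L_b$ are invertible once one of them is onto.

Take a constant $b=z$, and let $q=e^{2\pi iz}$. The equation $\varphi_t+z\varphi_y=\psi$ has an $H^1$ solution: solve it for each Fourier mode, starting from zero at $t=1$ if $k>0$ and at $t=0$ if $k\le0$. The homogeneous equation has the $H^1$ solutions
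\[
u_+(x,y+(1-t)z)+u_-(x,y-tz),\qquad u\in\mathcal H,
\]
which $\mathcal L_z$ sends to $(0,\mathcal M_qu)$. By Lemma \ref{l.Mq}, $\mathcal L_z$ is onto.

Equations \eqref{e.Phi} say that $\mathcal L_b\varphi=(-b,\ \id-f)$. This proves existence, uniqueness, and holomorphic dependence.

For a curve $\Gamma(y)=y+u(y)$ with $u\in H^{1/2}(\Sc)$, set
\[
\Area(\Gamma)=\int_0^1\Im\Gamma\;d\Re\Gamma=\Im\hat u_0-\pi\sum_kk|\hat u_k|^2 .
\]
This quantity is unchanged by reparametrization, and increases by $\Im c$ when $c$ is added to $\Gamma$. Also,
\[
\frac d{dt}\Area(\Phi(x,t,\cdot))=\Im\int\Phi_t\overline{\Phi_y}\,dy=-\int\Im b\,|\Phi_y|^2\,dy .
\]
Integrating in $t$ and $x$, and using the invariance of $\mu$, we get the equality in \eqref{e.area}. The inequality holds because $\int\Phi_y\,dy=1$.
\end{proof}

A real part of the field can be absorbed into the cocycle. Let $v(x,t,y)$ be real, $C^1$ in $y$, and bounded together with $\partial_y v$. Let $g_x$ be the map from time $0$ to time $1$ of the equation $\dot y=v$, and let $Y(x,t,y)$ be the solution that is equal to $y$ at time $1$. By the chain rule, $\tilde\Phi(x,t,y)=\Phi(x,t,Y(x,t,y))$ solves \eqref{e.Phi}, with the same $c$, for
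\begin{equation}\label{e.straight}
\tilde f_x=g_{Tx}\circ f_x,\qquad \tilde b=\frac{(b-v)(x,t,Y)}{\partial_yY}.
\end{equation}
In particular, $\tau(f,b)=\tau(\tilde f,\tilde b)$. We refer to this as \emph{straightening} $v$.

\subsection{Boundary values}

\begin{prop}\label{p.boundary}
Let $f$ satisfy \eqref{e.M}. Let $0<\eta\le1$, and let $b=\eta\beta$, where $|\beta|\le M$ and $\Im\beta\ge M^{-1}$.
\begin{itemize}
\item[(a)] We have $|\tau(f,b)-\rho(f)|\le C(M)$.
\item[(b)] Suppose that, along a sequence $\eta\to0$, the functions $\beta=\beta_\eta$ converge uniformly to $iw$, where $w$ is real and continuous in $y$, and that $\tau(f,\eta\beta_\eta)\to\tau_0$. Then $\pi|\tau_0-\rho(f)|^2\le\Lambda(f)\Im\tau_0$.
\end{itemize}
\end{prop}

\begin{proof}
This is a length--area argument. Write $\tau=\tau(f,b)$ and $\rho=\rho(f)$. Let $e_x$ be the measure on the circle with density $\int_0^1\Im b\,|\Phi_y|^2dt$, and use the same notation for its lift to $\R$. By \eqref{e.area}, $\E\,e_x(\Sc)=\Im\tau$.

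\smallskip
\emph{Step 1: displacement along an orbit.}
Let $\langle\Phi\rangle(x,y)$ be the average of $\Phi(x,\cdot,\cdot)$ over $[\frac13,\frac23]\times[y-\eta,y+\eta]$. Fix $N\geq 1$ and set
\[
\Delta(x,y)=\langle\Phi\rangle(T^Nx,f_x^N(y))-\langle\Phi\rangle(x,y)-\sum_{n=0}^{N-1}c(T^nx).
\]
The function $\langle\Phi\rangle(x,y)-y$ is periodic in $y$ and is bounded by an integrable function of $x$. Hence, for every invariant measure $\nu$,
\begin{equation}\label{e.Delta}
\int\Delta\,d\nu=N(\rho-\tau).
\end{equation}

Fix $(x,y)$. For $0\le n\le N$, $t\in[n,n+1]$, and $\xi\in\R$, put
\[
\Psi(t,\xi)=\Phi\bigl(T^nx,\,t-n,\,f^n_x(y+\eta\xi)\bigr)-\sum_{j=0}^{n-1}c(T^jx).
\]
By \eqref{e.Phi}, the traces match at integer times. So $\Psi$ is of class $H^1$ on bounded rectangles in $[0,N+1]\times\R$, and
\[
\Psi_t+B\Psi_\xi=0,\qquad B(t,\xi)=\frac{\beta(T^nx,\,t-n,\,f^n_x(y+\eta\xi))}{(f^n_x)'(y+\eta\xi)} .
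\]
By a change of variables,
\begin{equation}\label{e.energy}
\mathcal E_R:=\iint_{|\xi|\le R}\Im B\,|\Psi_\xi|^2\le\sum_{n=0}^Ne_{T^nx}\bigl([f_x^n(y)-r,\,f_x^n(y)+r]\bigr),
\end{equation}
where $r=M^NR\eta$. The number $\Delta$ is the difference of two averages of $\Psi$, taken with bounded densities supported in $\{|\xi|\le M^N\}$. Since $|\Psi_t|\le |B||\Psi_\xi|$, the Poincar\'e inequality gives
\begin{equation}\label{e.Poincare}
|\Delta|^2\le C(M,N)\,\mathcal E_R\qquad\text{for }R\ge M^N .
\end{equation}
Take $N=1$ and $R=M$. Then \eqref{e.Delta}--\eqref{e.Poincare} give $|\tau-\rho|^2\le C(M)\Im\tau$. As $\Im\tau\le|\tau-\rho|$, this proves (a).

\smallskip
\emph{Step 2: the sharp constant.}
Now let $R=M^{-N}\eta^{-1/2}$, so that $r=\sqrt\eta$. Put $C_\eta(x,y)=|\Delta|^2/\mathcal E_R$, with $0/0=0$. For small $\eta$ this function is bounded by $C(M,N)$. Let $S_n=\log(f^n_x)'(y)$. We claim that
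\begin{equation}\label{e.sharp}
\limsup_{\eta\to0}\pi C_\eta(x,y)\le\ell_N(x,y):=2\log\sum_{n=0}^Ne^{-S_n}+S_N+C(M).
\end{equation}

Take a subsequence that realizes the upper limit. Normalize $\Psi$ by an additive and a multiplicative constant, so that the first of the two averages is zero and $\mathcal E_R=1$. Since the maps are $C^1$, the coefficient $B$ converges boundedly and pointwise to $im(t)$, where
\[
m(t)=e^{-S_n}\,w(T^nx,t-n,f_x^n(y)),\qquad t\in(n,n+1).
\]
Passing to a further subsequence, we may assume that $\Psi$ converges weakly in $H^1$ on every bounded rectangle. The limit satisfies $\Psi_t+im\Psi_\xi=0$ and $\iint m|\Psi_\xi|^2\le1$. It therefore has the form $G(\xi-i\int_0^tm)$, where $G$ is holomorphic, with Dirichlet integral at most $1$, in a horizontal strip of width
\[
\Theta=\int_0^{N+1}m\le M\sum_{n=0}^Ne^{-S_n}.
\]

For such a function, $\pi|G(\zeta_1)-G(\zeta_2)|^2$ is at most the hyperbolic distance between $\zeta_1$ and $\zeta_2$. Indeed, by conformal invariance it suffices to consider $G=\sum a_n\zeta^n$ in the unit disc, with $\pi\sum n|a_n|^2\le1$, and then for $0<s<1$
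\[
\pi|G(s)-G(0)|^2\le\sum_{n\ge1}\frac{s^{2n}}n\le\log\frac{1+s}{1-s}.
\]

The two averages converge to averages of $G$ over two boxes. The first box lies in $\{|\Re\zeta|\le1\}$, at distance at least $1/(3M)$ from the boundary of the strip. The second lies in $\{|\Re\zeta|\le e^{-S_N}\}$, at distance at least $e^{-S_N}/(3M)$ from the boundary. So every point of either box is joined to the imaginary axis by a horizontal segment of hyperbolic length at most $C(M)$. A point at distance $s$ from the boundary is at hyperbolic distance $\log\cot\frac{\pi s}{2\Theta}\le\log\frac\Theta s$ from the middle line. Hence the distance between points of the two boxes is at most $\log\Theta+\log(\Theta e^{S_N})+C(M)$. This proves \eqref{e.sharp}.

If $\nu$ is ergodic, the Birkhoff theorem and bounded convergence give
\begin{equation}\label{e.ell}
\frac1N\int\ell_N\,d\nu\to2\max(-\lambda(\nu),0)+\lambda(\nu)=|\lambda(\nu)| .
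\end{equation}

\smallskip
\emph{Step 3: adding up the areas.}
Let $\nu_1,\dots,\nu_l$ be distinct ergodic measures, and take finite numbers $0<d_j\le d(\nu_j)$. The $\nu_j$ are mutually singular, so for almost every $x$ all atoms of $\sum_jd_j\nu_{j,x}$ have mass at most $1$. Fix $\varepsilon>0$. Let $X_\eta$ be the set of $x$ for which this measure gives mass at most $1+\varepsilon$ to every arc of length $2\sqrt\eta$. Then $\mu(X_\eta)\to1$. By the Fubini theorem, the numbers
\[
a_{j,\eta}=\int_{X_\eta\times\Sc}e_x\bigl([y-\sqrt\eta,y+\sqrt\eta]\bigr)\,d\nu_j
\]
satisfy $\sum_jd_ja_{j,\eta}\le(1+\varepsilon)\Im\tau$.

Split the integral \eqref{e.Delta} according to whether all of $x,Tx,\dots,T^Nx$ belong to $X_\eta$, and apply the Cauchy--Schwarz inequality and \eqref{e.energy} to both parts. The exceptional part tends to zero, because $C_\eta$ and $\Im\tau$ are bounded. Thus
\[
N|\tau-\rho|\le\Bigl(\int C_\eta\,d\nu_j\Bigr)^{1/2}\bigl((N+1)\,a_{j,\eta}\bigr)^{1/2}+o(1).
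\]
Let first $\eta\to0$ and then $N\to\infty$. By \eqref{e.sharp} and \eqref{e.ell},
\[
\pi|\tau_0-\rho|^2\le|\lambda(\nu_j)|\,\liminf_{\eta\to0}a_{j,\eta}.
\]
If $\tau_0=\rho$, there is nothing to prove. Otherwise all $\lambda(\nu_j)$ are non-zero, and
\[
\pi|\tau_0-\rho|^2\sum_j\frac{d_j}{|\lambda(\nu_j)|}\le(1+\varepsilon)\Im\tau_0 .
\]
Since $\varepsilon$, the measures $\nu_j$, and the numbers $d_j$ were arbitrary, (b) follows.
\end{proof}

\subsection{Proof of Theorems \ref{t.Thouless} and \ref{t.Herman}}

Let $D$ be a disc centered on $\R$, of radius at most $1$. Call a family of fields $b(z)=b(z;x,t,y)$ \emph{admissible} if it has the following properties. In a neighbourhood of $\overline D$ it is holomorphic in $z$, $C^1$ in $y$, and bounded together with $\partial_yb$. It is real for real $z$. Finally, $\Im b(z)\ge\delta\Im z$ on $D^+$ for some $\delta>0$.

Given a cocycle $f$, let $f_E$ be the cocycle obtained by straightening $b(E)$, and put $\tau(z)=\tau(f,b(z))$. As $\partial_Eb\ge\delta$, the function $\rho(E)$ is non-decreasing.

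\begin{lemma}\label{l.admissible}
For an admissible family, $\tau$ is bounded and holomorphic in $D^+$, and satisfies $\Im\tau(z)\ge\delta\Im z$. Inequality \eqref{e.disc} holds for every $E\in D\cap\R$.
\end{lemma}

\begin{proof}
Holomorphy and the lower bound are given by Proposition \ref{p.exist}. Let $z=E+i\eta$, and straighten $b(E)$. By \eqref{e.straight}, $\tau(z)=\tau(f_E,\tilde b)$, where
\begin{equation}\label{e.w}
\tilde b=\eta\,(iw+O(\eta)),\qquad w=\frac{\partial_Eb(E;x,t,Y)}{\partial_yY},
\end{equation}
and $\Im\tilde b/\eta$ is bounded away from zero. It remains to apply Proposition \ref{p.boundary}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.Thouless}]
Given $E_0\in J$, take $f=f_{E_0}$ and
\begin{equation}\label{e.b}
b(z;x,t,y)=(z-E_0)\,W_{E_0+t(z-E_0)}(x,y).
\end{equation}
On a small disc around $E_0$, the real part of $\partial_zb$ is bounded below by a positive constant, so the family is admissible. The curve $t\mapsto f_{E_0+t(E-E_0),x}(y)$ is a trajectory of the field $b(E;Tx,\cdot,\cdot)$. Hence straightening $b(E)$ gives the original cocycle $f_E$, and Lemma \ref{l.admissible} applies.
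\end{proof}

\begin{proof}[Proof of Theorem \ref{t.Herman}]
Here $b(z)=z$ is defined for all $z$. With $q=e^{2\pi iz}$, the solution of \eqref{e.Phi} is
\begin{equation}\label{e.explicit}
\Phi=y-tz+u_+(x,y+(1-t)z)+u_-(x,y-tz),\qquad u=\mathcal M_q^{-1}(\id-f).
\end{equation}
So $u$, $c-z$, and $\tau(z)-z$ are holomorphic functions of $q$ in the whole unit disc. The last one is bounded by Lemma \ref{l.admissible}.

Let $c_0$ be the value of $c-z$ at $q=0$. At this point the gluing condition reads
\begin{equation}\label{e.weld}
(\id+u_-(Tx))\circ f_x=\id+u_+(x)+c_0(x).
\end{equation}
For a fixed $x$, this equation has only one solution in $H^{1/2}$, by Lemma \ref{l.Mq} with a one-point base. The welding maps of $f_x$ give a solution. Indeed, the functions $\Phi_\pm(\zeta)-\zeta$ have finite Dirichlet integrals, since bounded parts of the half-cylinders have images of finite area. So $c_0=c_+-c_-$. Applying $\Area$ to both sides of \eqref{e.weld}, we find
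\begin{equation}\label{e.kappa}
\kappa(f_x)=\pi\Im c_0(x)=\pi^2\left(\|u_+(x)\|^2_{H^{1/2}}+\|u_-(Tx)\|^2_{H^{1/2}}\right),
\end{equation}
which vanishes only if $f_x$ is a rotation.

The mean value property in the variable $q$ gives $\int_0^1\gamma\,dE=\pi\,\E\Im c_0=\E\,\kappa(f_x)$. The inequality $\gamma\le\Lambda$ follows from \eqref{e.disc}.
\end{proof}

\begin{remark}\label{r.sharp}
Let $X$ be a point, $f=\id$, and $b(z)=v(y)+z$ with $v$ smooth and real. Then $1/\tau(z)=\int_0^1dy/(v(y)+z)$. Suppose that $v+E$ has zeros, all of them simple. Then $\rho(E)=0$ and
\[
-\frac1{\tau(E+i0)}=-\,\mathrm{p.v.}\!\int_0^1\frac{dy}{v(y)+E}+\frac{\pi i}{\Lambda(E)} .
\]
So equality holds in \eqref{e.disc}, but $\Re\tau(E+i0)\neq\rho(E)$ unless the principal value vanishes.
\end{remark}

\section{The dichotomy: proof of Theorem \ref{t.main}}\label{s.dich}

For an admissible family, set
\[
Z=\{E\in D\cap\R\mid\tau(E+i0)=\rho(E)\}.
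\]
By \eqref{e.disc}, the set $Z$ contains every $E$ with $\Lambda(E)=0$, and every $E$ at which $\tau(E+i0)$ exists and is real.

In the linear theory $\Re\tau$ is monotone on the real line, and this gives a finite derivative of $\tau$ almost everywhere. Here we have monotonicity only on $Z$, but that is enough.

\begin{lemma}\label{l.angular}
For almost every $E\in Z$,
\begin{equation}\label{e.angular}
\lim_{\eta\to0+}\frac{\tau(E+i\eta)-\rho(E)}{i\eta}=\rho'(E)<\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $E$ be a density point of $Z$ at which $\rho$ is differentiable, and put $\tau_\eta(\zeta)=(\tau(E+\eta\zeta)-\rho(E))/\eta$. Since $\Im\tau>0$ and $\rho'(E)\ge0$, the functions
\[
\frac1{\tau_\eta(\zeta)+i}-\frac1{\rho'(E)\zeta+i}
\]
are holomorphic and bounded by $2$ on half-discs that exhaust the upper half-plane. By the choice of $E$, their boundary values tend to zero in measure on every bounded interval. By the Poisson formula, their values at $\zeta=i$ tend to zero.
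\end{proof}

From now on the family is given by \eqref{e.b}. We denote by $P(z)\in L^2(X\times A)$ the function $\Phi_y$ that corresponds to $b(z)$.

\begin{lemma}\label{l.density}
Suppose that \eqref{e.angular} holds. Then $f_E$ has an invariant measure with a density $p\in L^2(X\times\Sc)$ that satisfies \eqref{e.derivative}. As $\eta\to0$, the functions $P(E+i\eta)$ converge in norm to the function $P(E)$ defined by
\[
P(E)(x,t,Y)\,\partial_yY=p(x,y),
\]
where $Y=Y(x,t,y)$ is the change of coordinates that straightens $b(E)$.
\end{lemma}

\begin{proof}
Straighten $b(E)$. Let $\tilde\Phi=y+\tilde\varphi$ be the resulting solution for $z=E+i\eta$, and let $p_\eta=\tilde\Phi_y$. The function $w$ from \eqref{e.w} satisfies $\int_0^1w\,dt=W_E$, by the formula for the derivative of a flow with respect to a parameter. By \eqref{e.area} and \eqref{e.angular},
\begin{equation}\label{e.norm}
\E\int_Aw\,|p_\eta|^2\to\rho'(E).
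\end{equation}
So $p_\eta$ is bounded in $L^2$, and $\tilde\Phi_t=-\tilde b\,p_\eta$ tends to zero in $L^2$.

Let $p$ be a weak limit point of $p_\eta$. It does not depend on $t$, and $\int p\,dy=1$. The gluing condition is a bounded linear equation for $\tilde\varphi$, so it passes to the limit. Differentiating it, we get
\begin{equation}\label{e.invariant}
p(Tx,f_{E,x}(y))\,f'_{E,x}(y)=p(x,y).
\end{equation}
By \eqref{e.norm}, $\E\int W_E|p|^2dy\le\rho'(E)$. So far $p$ is complex valued.

Let $p_1\in L^2$ be the density of any invariant measure $\nu$ of $f_E$. By the invariance of $\nu$ and \eqref{e.Phi},
\begin{align*}
\int\bigl(\tilde\varphi(x,0,y)-\tilde\varphi(x,1,y)\bigr)\,d\nu
&=\int\bigl(\tilde\varphi(Tx,0,f_{E,x}(y))-\tilde\varphi(x,1,y)\bigr)\,d\nu\\
&=\int\bigl(c(x)+y-f_{E,x}(y)\bigr)\,d\nu .
\end{align*}
That is,
\begin{equation}\label{e.cross}
\tau(E+i\eta)-\rho(E)=\E\int_A\tilde b\,p_\eta\,p_1 .
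\end{equation}
Dividing by $i\eta$ and passing to the limit, we obtain
\begin{equation}\label{e.pair}
\rho'(E)=\E\int W_E\,p\,p_1\,dy .
\end{equation}

The function $|p|$ also satisfies \eqref{e.invariant}. By ergodicity, $\int|p|\,dy$ is a constant $m\ge1$. Taking $p_1=|p|/m$ in \eqref{e.pair}, we get
\[
\rho'(E)\le m\rho'(E)=\E\int W_E\,|p|\Re p\,dy\le\E\int W_E\,|p|^2dy\le\rho'(E).
\]
Hence $p\ge0$, and \eqref{e.derivative} holds. If $p_1$ is another weak limit point, then \eqref{e.derivative} and \eqref{e.pair} give $\E\int W_E(p-p_1)^2dy=0$. So $p_\eta\to p$ weakly. By \eqref{e.norm} and \eqref{e.derivative}, the weighted norms converge as well, and the convergence is strong.
\end{proof}

To show that $p$ does not vanish, we use a vector valued form of Privalov's uniqueness theorem.

\begin{lemma}\label{l.Privalov}
Let $\Omega$ be a probability space, let $P:D^+\to L^2(\Omega)$ be holomorphic, and let $Z\subset D\cap\R$ have positive measure. Suppose that for almost every $E\in Z$ the function $P$ is bounded near $E$ in the cone $\{|\Re z-E|<\Im z\}$, and that $P(E+i\eta)$ converges in norm to some $P(E)$. Then there is a partition $\Omega=\Omega_0\sqcup\Omega_1$ with the following properties. For every $z\in D^+$, we have $P(z)=0$ almost everywhere on $\Omega_0$. For almost every $E\in Z$, we have $P(E)\ne0$ almost everywhere on $\Omega_1$.
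\end{lemma}

\begin{proof}
Choose a version of $P(z)(\omega)$ that is holomorphic in $z$ for almost every $\omega$. Let $\Omega_0$ be the set of $\omega$ for which it vanishes identically.

Up to a null set, $Z$ is a countable union of compact sets $Z'$ such that, for some $r>\operatorname{diam}Z'$, the function $P$ is bounded on the domain
\[
V=\{z\mid\operatorname{dist}(\Re z,Z')<\Im z<r\}\subset D^+ .
\]
This is a Jordan domain with rectifiable boundary. Compose $P$ with a Riemann map from the unit disc to $V$. The Taylor coefficients of the composition are square summable in $L^2(\Omega)$, so for almost every $\omega$ we get a function of the Hardy class $H^2$. For $\omega\in\Omega_1$, it has non-zero non-tangential limits almost everywhere.

The Riemann map preserves null sets on the boundary, and preserves angles at almost every boundary point \cite[Chapter 6]{P}. At density points of $Z'$, the tangent to $\partial V$ is horizontal. Hence $\lim_{\eta\to0}P(E+i\eta)(\omega)$ exists and is non-zero for almost every $(E,\omega)\in Z'\times\Omega_1$. For almost every $E$, this pointwise limit coincides with the limit in norm.
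\end{proof}

Our function $P$ satisfies these assumptions. Indeed, $\|P(z)\|^2\le C\Im\tau(z)/\Im z$ by \eqref{e.area}. If \eqref{e.angular} holds at $E$, this ratio is bounded on the vertical segment above $E$, and by the Harnack inequality it is bounded in the cone.

\begin{proof}[Proof of Theorem \ref{t.main}]
All invariant measures of a measurably Morse--Smale cocycle are atomic on the fibers, so (i) and (ii) exclude each other. The statement is local in $E$, and (i) holds outside $Z$. It remains to prove (ii) for almost every $E\in Z$. Lemmas \ref{l.angular} and \ref{l.density} give the density $p$ and formula \eqref{e.derivative}.

\smallskip
\emph{Positivity.} For $z\in D^+$ and almost every $x$, the function $\Phi(x,\cdot,\cdot)$ is a non-constant $H^1$ solution of a uniformly elliptic Beltrami equation. In other words, it is a non-constant quasiregular map. The Jacobian of such a map is non-zero almost everywhere \cite[Sections 3.7 and 5.5]{AIM}, and here its absolute value is $\Im b\,|\Phi_y|^2$. So the set $\Omega_0$ in Lemma \ref{l.Privalov} is null. Therefore, for almost every $E\in Z$, we have $p>0$ almost everywhere. Then each $h_x$ is a homeomorphism, and integrating \eqref{e.invariant} gives the conjugacy.

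\smallskip
\emph{Uniqueness.} Let $Z_1$ be the set of parameters for which such a conjugacy exists, but there is a second invariant measure $\nu$. We show that $Z_1$ is countable. For $E\in Z_1$, the measures $(h_x)_*\nu_x$ are not almost surely Lebesgue. So for some $k\neq0$ the coefficient $a(x)=\int e^{-2\pi ikh_x}d\nu_x$ is not almost surely zero. The bounded function
\[
\chi_E(x,y)=a(x)\,e^{2\pi ikh_x(y)}
\]
is invariant under the skew product, and its derivative $\chi_E'$ in $y$ is a non-zero element of $L^2(X\times\Sc)$.

Suppose that $Z_1$ is uncountable. Since $L^2$ is separable, there are $E\in Z_1$ and $E_n\in Z_1\setminus\{E\}$ with $E_n\to E$ and $\chi'_{E_n}\to\chi'_E$ in $L^2$. Let $g_s$ act on the fiber over $Tx$ by $f_{s,x}\circ f_{E,x}^{-1}$. The invariance of the two functions and a change of variables give
\[
\E\int(\chi_{E_n}\circ g_{E_n}-\chi_{E_n})\,\overline{\chi'_E}\,dy=0 .
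\]
The quotient $(\chi_{E_n}\circ g_{E_n}-\chi_{E_n})/(E_n-E)$ is the average of $(W_s\chi'_{E_n})\circ g_s$ over $s$ between $E$ and $E_n$. It therefore converges in $L^2$ to $W_E\chi_E'$. We get $\E\int W_E|\chi'_E|^2dy=0$, a contradiction.
\end{proof}

\section{Non-zero exponents: proof of Theorems \ref{t.Kotani} and \ref{t.dense}}\label{s.appl}

\subsection{Non-deterministic cocycles}

\begin{proof}[Proof of Theorem \ref{t.Kotani}]
Take $b(z)=z$, and suppose that $Z$ has positive measure. We show that $f$ is deterministic.

For $N\le\infty$, let $\mathcal F_N$ be the $\sigma$-algebra generated by the maps $f_{T^nx}$ with $n<N$. Proposition \ref{p.exist} can be applied to the factor $\mathcal F_\infty$. By uniqueness, $P(z)$ is $\mathcal F_\infty$-measurable as a function of $x$. So is the density $p$ from Lemma \ref{l.density}.

In fact, $p$ is $\mathcal F_0$-measurable. Let $\mathcal T$ be the operator that pushes densities forward by the skew product of $f+E$. It is an isometry of $L^1(X\times\Sc)$, and it fixes $p$. Put $p_N=\E(p\,|\,\mathcal F_N)$. Then $\mathcal T^Np_N$ is $\mathcal F_0$-measurable, and
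\[
\|\mathcal T^Np_N-p\|_1=\|p_N-p\|_1\to0 .
\]

We have $P(E)(x,t,y)=p(x,y+(1-t)E)$. So the holomorphic function $P(z)-\E(P(z)\,|\,\mathcal F_0)$ has zero boundary values almost everywhere on $Z$. By Lemma \ref{l.Privalov}, it vanishes identically. By \eqref{e.explicit}, $u_+(x)$ is then $\mathcal F_0$-measurable for all $q\neq0$, and hence for $q=0$.

By \eqref{e.weld}, at $q=0$ the function $u_+(x)$ determines the welding map $\Phi_+$ of $f_x$, normalized by $c_+=0$. This map determines the Jordan curve. The curve determines $\Phi_-$ up to a real translation of the argument. So $f_x=\Phi_-^{-1}\circ\Phi_+$ is determined up to an additive constant. Thus $u_+(x)$ is an injective Borel function of $f'_x$, and $f'_x$ is $\mathcal F_0$-measurable.
\end{proof}

\subsection{Density}

\begin{proof}[Proof of Theorem \ref{t.dense}]
Fix $\varepsilon>0$ and an integer $k\ge1$, and let $D$ be the unit disc. Following \cite{Av}, consider
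\[
b(z,s)=\varepsilon\left(z+s(1-z^2)\cos2\pi ky\right),\qquad |s|<\tfrac12 .
\]
The bounds
\begin{equation}\label{e.cone}
\varepsilon(1-2|s|)\Im z\le\Im b(z,s)\le2\varepsilon\Im z
\end{equation}
hold for $z\in D^+$ and real $s$. They also hold for complex $s$ when $z$ lies on the upper unit semicircle $\Gamma$, since there $|1-z^2|=2\Im z$. Put $\tau(z,s)=\tau(f,b(z,s))$.

For real $s$ the family $b(\cdot,s)$ is admissible, so $\tau(\cdot,s)$ is bounded. Let $\sigma$ be the harmonic measure of $D^+$ at the point $i/2$. Then
\[
I(s):=\int_{-1}^1\Im\tau(E+i0,s)\,d\sigma(E)=\Im\tau(i/2,s)-\int_\Gamma\Im\tau(z,s)\,d\sigma(z).
\]
The first term on the right is real-analytic in $s$. For $z\in\Gamma$, the function $\tau(z,s)$ is holomorphic in the disc $|s|<\frac12$. It is bounded on compact subsets of that disc, uniformly in $z$: straighten $\Re b$, and apply \eqref{e.cone} and Proposition \ref{p.boundary}(a). Hence $I$ is real-analytic on $(-\frac12,\frac12)$.

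We claim that $I(\frac14)>0$ when $k$ is large. Suppose that $I(\frac14)=0$. Then for $s=\frac14$ the set $Z$ has full measure in $(-1,1)$. By Lemmas \ref{l.admissible} and \ref{l.angular}, $\rho'\ge\varepsilon/2$ almost everywhere. Since $\rho$ is monotone,
\begin{equation}\label{e.growth}
\rho(\tfrac15)-\rho(-\tfrac15)\ge\varepsilon/5 .
\end{equation}
On the other hand, the fields $b(\pm\frac15,\frac14)=\varepsilon(\pm\frac15+\frac6{25}\cos2\pi ky)$ have a zero in every arc of length $1/k$. So their time-one maps move points by at most $1/k$. The rotation number is continuous under uniform convergence of cocycles, because $|n\rho(f)-\E f^n_x(0)|\le1$ for all $n$. Hence both numbers $\rho(\pm\frac15)$ tend to $\rho(f)$ as $k\to\infty$. For large $k$ this contradicts \eqref{e.growth}.

Fix such a $k$. By analyticity, $I(s)>0$ for all sufficiently small $s>0$. For each such $s$ there is $E\in(-1,1)$ with $\Im\tau(E+i0,s)>0$. Let $g$ be the time-one map of $b(E,s)$. By \eqref{e.disc}, the cocycle $(g\circ f_x)$ has $\Lambda>0$. When $s$ is small, $g$ is within $2\varepsilon$ of the identity on any given strip. Since $\varepsilon$ was arbitrary, the theorem follows.
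\end{proof}

\end{document}
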